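\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{Defi}{Definition}

\title{Deterministic FPTAS for counting list-colorings with $(1+\epsilon)\Delta$ colors\\ and no degree bound: graphs with few four-cycles, and dense graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm which approximately counts list colorings when every list has at least $\alpha\Delta$ colors. Here $\Delta$ is the maximum degree and $\alpha>1$ is an arbitrary constant. We assume that $\Delta$ exceeds a constant, and that each node lies on at most $\theta\Delta^3$ cycles of length four for a small $\theta=\theta(\alpha)$. The running time is polynomial with an exponent depending on $\alpha$ alone, so we obtain an FPTAS even when the degrees and the lists grow with the graph. We extend the result to \emph{all} graphs in which $\Delta$ is a constant fraction of the number of nodes. There the constant $1$ cannot be lowered unless P$=$NP. For unbounded degrees, the best published deterministic FPTAS requires $\alpha>2$.

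The proof shows that a partition function has no zeros in a complex region whose width does not depend on $\Delta$. We do not contract the computation tree one level at a time. Instead we prove a linear decay estimate, in which the dependence of a marginal on the history of the computation is averaged out by random probes. A maximum principle turns this estimate into the absence of zeros.
\end{abstract}

\section{Introduction}

This paper concerns deterministic algorithms for approximately counting the list colorings of a graph. Every node has a list of colors, and a list coloring picks one color from each list so that adjacent nodes receive different colors. Such colorings can be found greedily when the lists are larger than the maximum degree $\Delta$, and it is widely believed that they can then also be counted approximately. With $q<\Delta$ colors and $q$ even, counting is hard even on triangle-free graphs \cite{GSV}.

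Markov chains give randomized algorithms on all graphs for $q>2\Delta$ \cite{Jerrum}, for $q>11\Delta/6$ \cite{Vigoda}, and most recently for $q\ge(1+1/e+\epsilon)\Delta$ with $\Delta$ large \cite{Yang}. For large $\Delta$, the ratio $q/\Delta$ can be brought arbitrarily close to one when the girth is at least seven \cite{JMV} or at least five \cite{ChenLiu}.

Gamarnik and Katz \cite{GK}, building on Weitz \cite{Weitz}, gave the first deterministic algorithm. It applies to triangle-free graphs with lists of size $\alpha\Delta+\beta$, $\alpha>2.8432\ldots$. It is polynomial for lists of constant size and takes time $2^{O(\log^2n)}$ otherwise. They conjectured that correlation decay on their computation tree persists down to $\Delta+2$ colors. This leaves two questions: how small can $\alpha$ be, and can the degree be unbounded? For constant $\Delta$, the ratio was lowered to $2.58$ \cite{LuYin}, to $2$ on all graphs and $1.764$ on triangle-free graphs \cite{LSS}, and to $1.809$ for $\Delta\ge125$ \cite{CFGZZ}. The last paper also reaches $\Delta+3$ colors when the girth is large in terms of $\Delta$. In all of these the exponent of the running time grows with $\Delta$. Yin and Zhang \cite{YZ} recently removed this dependence for $q\ge(2+\epsilon)\Delta$.

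We answer both questions at once for two classes of graphs: every $\alpha>1$ suffices, with no bound on the degree. The first class consists of the graphs in which each node lies on at most a small fraction of the $\Theta(\Delta^3)$ possible four-cycles. It contains all graphs of girth at least five, so our result matches the threshold of the randomized algorithm of \cite{ChenLiu}. The second class consists of all dense graphs, with no restriction on cycles or cliques. For this class we know of no published algorithm, even a randomized one, below the ratio $1+1/e$. We do not prove the conjecture of \cite{GK} in full. The slack we need is $\epsilon\Delta$ rather than $2$, and sparse graphs with many four-cycles, including triangle-free ones, are not covered.

As in \cite{YZ}, we allow nodes to be vacant, evaluate the partition function when vacancies are frequent, and extrapolate by Barvinok's method \cite{Barvinok}. Our contribution is the zero-free region this requires. The recursion of \cite{GK} asks for marginals in instances that differ from color to color. The contraction available near $\alpha=1$, on the other hand, is an $\ell_2$ bound across the colors of a single instance, as in \cite{CLMM}. We show that the instances can be interchanged. A bounded quantity cannot be correlated with many nearly independent observations, and this gives the required bound on second differences. The idea is related to the pinning lemma \cite{Montanari,RT}. Making the observations shortens the lists, so the usual induction over instances does not close. We replace it by a maximum principle.

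Section~\ref{s:main} states the main result, and Section~\ref{s:prelim} collects the recursions and bounds we use. Section~\ref{s:alg} describes the algorithm. Section~\ref{s:cd} contains the principal technical result, Theorem~\ref{t:zero}. Dense graphs are treated in Section~\ref{s:dense}. Section~\ref{s:comp} compares our argument with those based on spatial decay, and Section~\ref{s:concl} lists open problems.

\section{Definitions and the main result}\label{s:main}

Let $G=(V,E)$ be a simple graph and let $N(v)$ be the set of neighbors of $v$. Each node has a list $L(v)\subset\{1,\ldots,q\}$, and $Z(G,L)$ is the number of list colorings. The size of the input is $n=\max\{|V|,|E|,q\}$. From now on $\Delta$ is any upper bound on the degrees, and $\epsilon\in(0,1)$ is fixed. Our assumptions are that, for every node $v$,
\begin{align}
&|L(v)|\ge |N(v)|+\epsilon\Delta,\label{e:slack}\\
&v\text{ lies on at most }\theta\Delta^3\text{ cycles of length four}.\label{e:cycles}
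\end{align}
Condition (\ref{e:cycles}) holds, for example, if no two nodes have more than $2\theta\Delta$ common neighbors.

\begin{Defi}
A deterministic algorithm is an FPTAS for $Z(G,L)$ if, given $\delta\in(0,1)$, it returns $\hat Z$ with $|\hat Z/Z(G,L)-1|\le\delta$ in time polynomial in $n$ and $1/\delta$.
\end{Defi}

As in \cite{YZ}, time counts arithmetic operations and comparisons.

\begin{theorem}\label{t:main}
For every $\epsilon\in(0,1)$ there are $\theta>0$ and $\Delta_0$ such that $Z(G,L)$ has a deterministic FPTAS on the pairs satisfying (\ref{e:slack}) and (\ref{e:cycles}) with $\Delta\ge\Delta_0$. The exponent of the running time depends only on $\epsilon$.
\end{theorem}

Taking $\epsilon=\min(\alpha-1,1/2)$, $\beta=\epsilon\Delta_0$, and replacing $\Delta$ by $\max(\Delta,\Delta_0)$ gives the following.

\begin{coro}
For every $\alpha>1$ there is $\beta$ such that $Z(G,L)$ has a deterministic FPTAS on all graphs without four-cycles, of arbitrary maximum degree $\Delta$, whose lists have size at least $\alpha\Delta+\beta$.
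\end{coro}

\section{Preliminary technical results}\label{s:prelim}

Throughout, $C$ denotes a constant depending only on $\epsilon$, whose value may change from line to line, and $\Delta$ is large in terms of $\epsilon$.

\subsection{Basic recursion}

An \emph{instance} $I$ consists of a set $U\subset V$ and lists $L_I(v)\subset L(v)$, $v\in U$. When we work in an instance, sets of nodes such as $N(v)$ are intersected with $U$. The \emph{slack} of $v$ is $s_I(v)=|L_I(v)|-|N(v)\cap U|$. We call $I$ \emph{admissible} if all slacks are at least $\epsilon\Delta/4$.

A \emph{configuration} $\sigma$ gives each $v\in U$ either a color from $L_I(v)$ or the symbol $\circ$ (vacant), so that adjacent nodes never share a color. For $y\in\mathbb{C}$ let
\[
Z_y(I)=\sum_\sigma (y\Delta)^{|\sigma^{-1}(\circ)|}.
\]
Thus $Z_0(G,L)=Z(G,L)$, and the empty instance has $Z_y=1$.

A \emph{move} is either the deletion of a node, or a \emph{ban} $(c,T)$, which removes the color $c$ from the lists in a set $T$ of at most $\Delta$ nodes. We write $I+M$ for the result of a move $M$, and $I-v$ for a deletion. Moves commute, and each lowers any slack by at most one. Let $B_K(I)$ be the set of instances reachable from $I$ in at most $K$ moves. Set
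\[
I^{v=\circ}=I-v,\qquad I^{v=c}=I-v+(c,N(v)).
\]
Neither operation lowers any slack.

Fix a real $y_0\in[0,200]$ and a complex $y$ with $|y-y_0|\le\rho$. If all slacks are positive, then $Z_{y_0}(I)\ge1$ by greedy coloring. Let $\mu_I$ be the probability measure on configurations with the weights of $Z_{y_0}(I)$, and let $p_I(v,a)=\mu_I(\sigma_v=a)$. Define
\[
h(I)=\frac{Z_y(I)}{Z_{y_0}(I)},\qquad e_I(v,a)=h(I^{v=a})-h(I),\qquad g(I)=\max_{v,a}|e_I(v,a)|,
\]
where $a$ ranges over $L_I(v)\cup\{\circ\}$. The following is a linear form of the recursion of \cite{GK}.

\begin{prop}
Let $I$ be admissible, $v\in U$ and $c\in L_I(v)$. Then
\begin{align}
h(I+(c,\{v\}))-h(I)&=-\frac{p_I(v,c)}{1-p_I(v,c)}\,e_I(v,c),\label{e:ban}\\
\Big|\sum_a p_I(v,a)e_I(v,a)\Big|&\le\frac{4\rho}{\epsilon}|h(I-v)|.\label{e:mean}
\end{align}
\end{prop}

\begin{proof}
For (\ref{e:ban}), divide the identity $Z_y(I)=Z_y(I+(c,\{v\}))+Z_y(I^{v=c})$ by $Z_{y_0}(I)$. Similarly, $Z_y(I)=y\Delta Z_y(I-v)+\sum_cZ_y(I^{v=c})$ gives
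\[
h(I)=\sum_ap_I(v,a)h(I^{v=a})+(y-y_0)\Delta\frac{Z_{y_0}(I-v)}{Z_{y_0}(I)}h(I-v).
\]
The ratio of partition functions is at most $1/s_I(v)$, which proves (\ref{e:mean}).
\end{proof}

\subsection{Upper and lower bounds}

Let $A_v(c)$ be the indicator that no neighbor of $v$ has color $c$, and put
\[
\ell_v=y_0\Delta+|L_I(v)|,\qquad R_v=y_0\Delta+\sum_{c\in L_I(v)}A_v(c),\qquad \pi_v(c)=1\{c\in L_I(v)\}\frac{A_v(c)}{R_v}.
\]
Then $\pi_v(c)$ is the conditional probability of $\sigma_v=c$ given all other nodes.

\begin{lemma}\label{l:bounds}
In an admissible instance, $R_v$ and $|L_I(v)|$ lie in $[\ell_v/C,\ell_v]$, and $\pi_v(c)\le4/(\epsilon\Delta)$. A ban $(c,T)$ conditions $\mu_I$ on an event of probability at least $\max(1/C,1-C|T|/\Delta)$. The measure $\mu_{I-v}$ has density at most $C$ with respect to the marginal of $\mu_I$ on $U\setminus\{v\}$.
\end{lemma}

\begin{proof}
We have $R_v\ge\epsilon\Delta/4$, $\ell_v-R_v\le\Delta$ and $y_0\le200$, which gives the first claims. The color $c$ avoids $T$ with probability at least $(1-4/(\epsilon\Delta))^{|T|}$. The density in the last claim is proportional to $1/R_v$.
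\end{proof}

\subsection{The mean-field recursion}

Fix an admissible instance. For a real array $S=(S_v(c))$, indexed by $v\in U$ and all colors $c$, put
\[
R_v[S]=y_0\Delta+\sum_{c\in L_I(v)}e^{-S_v(c)},\quad Q_v[S](c)=1\{c\in L_I(v)\}\frac{e^{-S_v(c)}}{R_v[S]},\quad (\cT S)_v(c)=\sum_{u\in N(v)}Q_u[S](c).
\]
The next lemma says that approximate fixed points of $\cT$ are close to each other. Its proof uses a square-root potential, in the spirit of \cite{CLMM}. We write $\|\cdot\|$ for the $L^2$ norm of a random variable.

\begin{lemma}\label{l:mf}
Let $S,S'$ be random arrays with entries bounded by $C$ in absolute value. Suppose that all entries of $S-\cT S$ and $S'-\cT S'$ have norm at most $\eta$. Then all entries of $S-S'$ have norm at most $C\eta$.
\end{lemma}

\begin{proof}
Let $x_u(c)=\sqrt{Q_u[S](c)}$, and define $x'$ from $S'$ in the same way. For a family $x$ with all Euclidean norms $|x_u|\le1$, let $\Sigma_v(c)=\sum_{u\in N(v)}x_u(c)^2$ and $\psi_v(x)(c)=\sqrt{Q_v[\Sigma](c)}$. For our $x$ we have $x_u(c)\le C\Delta^{-1/2}$, so $\Sigma=\cT S$ is bounded. The hypothesis therefore gives
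\begin{equation}\label{e:approx}
\|x_v(c)-\psi_v(x)(c)\|\le C\eta\,\ell_v^{-1/2},
\end{equation}
and likewise for $x'$.

Let $d$ be the degree of $v$ and $\xi=d/|L_I(v)|\le(1+\epsilon/4)^{-1}$. Since $\sum_c\Sigma_v(c)\le d$, Jensen's inequality gives $R_v[\Sigma]\ge n_v:=|L_I(v)|e^{-\xi}$. Moreover
\[
\frac{d}{e\,n_v}=\xi e^{\xi-1}\le r^2
\]
for some $r=r(\epsilon)<1$.

Move along the segment from $x$ to $x'$, and let $m_c=2\sum_{u\in N(v)}x_u(c)\dot x_u(c)$. The derivative of $\log Q_v(c)$ is $-m_c+\sum_bQ_v(b)m_b$. Subtracting the mean does not increase a second moment, so
\[
|\dot\psi_v|^2\le\frac14\sum_cQ_v(c)m_c^2\le\sum_cQ_v(c)\Sigma_v(c)\sum_{u\in N(v)}\dot x_u(c)^2\le\frac1{e\,n_v}\sum_{u\in N(v)}|\dot x_u|^2 .
\]
The last step uses $se^{-s}\le1/e$. Together with (\ref{e:approx}), this shows that $D=\max_v\|\,|x_v-x_v'|\,\|$ satisfies $D\le rD+C\eta$. Hence $D\le C\eta$, and
\[
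\|R_v[\cT S]-R_v[\cT S']\|\le2\Delta D\le C\eta\ell_v .
\]

Now fix a color $c$ and let $D_c=\max_v\|x_v(c)-x_v'(c)\|$. The function $w\mapsto e^{-|w|^2/2}$ is $e^{-1/2}$-Lipschitz. Thus the last display and (\ref{e:approx}) give $D_c\le rD_c+C\eta\Delta^{-1/2}$. It follows that
\[
\|(\cT S-\cT S')_v(c)\|\le\Delta\cdot C\Delta^{-1/2}D_c\le C\eta,
\]
which proves the lemma.
\end{proof}

\section{Algorithm and complexity}\label{s:alg}

\subsection{Description of the algorithm}

We use the following result as a subroutine.

\begin{theorem}[Yin and Zhang {\cite[Theorem 3]{YZ}}]\label{t:yz}
Let each node $v$ of a simple graph carry a probability vector $\lambda_v$ on $k$ spins, and let each edge carry weights $A_{vu}(a,b)=A_{uv}(b,a)\in[0,1]$. Suppose that
\[
\sum_{u\in N(v)}\sum_b\lambda_u(b)(1-A_{vu}(a,b))\le1/100
\]
for all $v$ and $a$. Then $\sum_\sigma\prod_v\lambda_v(\sigma_v)\prod_{vu\in E}A_{vu}(\sigma_v,\sigma_u)$ can be computed deterministically with relative error $\eta$ in time polynomial in $|V|$, $k$ and $1/\eta$.
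\end{theorem}

Give $\circ$ the weight $y\Delta$ and each listed color the weight one, and normalize. For real $y\ge100$ the sum in the hypothesis is at most $1/y$, so the theorem applies to $Z_y(G,L)$.

Let $\rho$ be the constant of Theorem~\ref{t:zero} below, and let $\Omega$ be the open $\rho$-neighborhood of $[0,200]$ in $\mathbb{C}$. By \cite[Lemma 2.2.3]{Barvinok}, there are $r_1>1$ and a real polynomial $\phi$ with $\phi(0)=150$ and $\phi(1)=0$ which maps the disc $|s|\le r_1$ into $\Omega$. After a small perturbation its coefficients are rational. Fix $r_2\in(1,r_1)$ and a rational $s_*\in(0,1)$ with $r_2-s_*>1$ and $\phi([0,s_*])\subset[100,200]$. All of these depend only on $\epsilon$.

\medskip
\noindent\textbf{Algorithm Extrapolate}

\smallskip
\noindent INPUT: A pair $(G,L)$, the bound $\Delta$, and a positive integer $k$.

\noindent BEGIN

For $j=0,\ldots,k$ set $s_j=js_*/k$ and $w_j=\prod_{i\ne j}(1-s_i)/(s_j-s_i)$.

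Using Theorem~\ref{t:yz}, compute $f_j$ with $|f_j-\log Z_{\phi(s_j)}(G,L)|\le(s_*/4e)^k$.

\noindent END

\noindent OUTPUT: $\hat Z=\exp(\sum_jw_jf_j)$, computed with relative error $2^{-k}$.

\subsection{Complexity}

\begin{prop}\label{p:time}
The algorithm runs in time $2^{O(k)}n^{O(1)}$, and $\sum_j|w_j|\le(2e/s_*)^k$.
\end{prop}

\begin{proof}
There are $k+1$ calls to Theorem~\ref{t:yz}, each with accuracy $2^{-O(k)}$, and $\Delta\le q/\epsilon$ by (\ref{e:slack}). Also $|w_j|\le(k/s_*)^k/(j!(k-j)!)$, and these bounds sum to $(2k/s_*)^k/k!\le(2e/s_*)^k$.
\end{proof}

\section{Correlation decay}\label{s:cd}

The accuracy of the algorithm rests on the following result.

\begin{theorem}\label{t:zero}
There are $\rho,\theta>0$ and $\Delta_0$, depending only on $\epsilon$, with the following property. If (\ref{e:slack}) and (\ref{e:cycles}) hold with $\Delta\ge\Delta_0$, then for $y_0\in[0,200]$ and $|y-y_0|\le\rho$,
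\[
|Z_y(G,L)|\ge e^{-|V|}Z_{y_0}(G,L).
\]
\end{theorem}

We deduce the main theorem first.

\begin{proof}[Proof of Theorem~\ref{t:main}]
The function $f(s)=\log Z_{\phi(s)}(G,L)$ is analytic for $|s|\le r_1$, and its real part is $O(n\log n)$. By the Borel--Carath\'eodory inequality, $|f|=O(n\log n)$ for $|s|\le r_2$. Hermite's interpolation formula gives
\[
f(1)-\sum_jw_jf(s_j)=\frac1{2\pi i}\oint_{|\zeta|=r_2}\frac{f(\zeta)}{\zeta-1}\prod_{j=0}^k\frac{1-s_j}{\zeta-s_j}\,d\zeta=O\big((r_2-s_*)^{-k}n\log n\big).
\]
By Proposition~\ref{p:time}, replacing $f(s_j)$ by $f_j$ costs at most $2^{-k}$. Since $f(1)=\log Z(G,L)$, a choice $k=O(\log(n/\delta))$ suffices.
\end{proof}

Theorem~\ref{t:zero} follows from a decay estimate for the increments of $h$.

\begin{prop}\label{p:decay}
There are $K,\rho_0,\theta,\Delta_0$, depending only on $\epsilon$, with the following property. Assume (\ref{e:cycles}), $\rho\le\rho_0$ and $\Delta\ge\Delta_0$. Then every instance $J$ with all slacks at least $\epsilon\Delta/3$ satisfies
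\[
g(J)\le\Gamma/2,\qquad\text{where}\quad\Gamma=\max_{I\in B_K(J)}\big(g(I)+\sqrt\rho\,|h(I)|\big).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:zero}]
For an integer $j$ let $K'=jK+2$ and $\kappa=\epsilon/(7K')$. Choose $j$, and then $\rho\le\rho_0$, so that
\begin{equation}\label{e:choice}
e\,(2^{1-j}+\sqrt\rho)<\epsilon\kappa/16,\qquad 1+4\rho/\epsilon<e^\kappa .
\end{equation}
This is possible because $\kappa$ is of order $1/j$. Increase $\Delta_0$ so that $K'\le\epsilon\Delta/12$. If all slacks of $J$ are at least $\epsilon\Delta/2$, then $j$ applications of Proposition~\ref{p:decay} give
\begin{equation}\label{e:grad}
g(J)\le(2^{1-j}+\sqrt\rho)\max_{B_{K'}(J)}|h|.
\end{equation}

For an admissible instance $I$ with node set $U$, define the penalty
\[
\Phi(I)=\kappa|V\setminus U|+\frac\kappa\Delta\sum_{v\in U}\Big(|L(v)\setminus L_I(v)|+\frac6\epsilon\big(\epsilon\Delta-s_I(v)\big)_+\Big).
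\]
A move raises $\Phi$ by at most $7\kappa/\epsilon=1/K'$. Let $I$ maximize $|h|e^{-\Phi}$ among admissible instances. The empty instance has $h=1$ and $\Phi=\kappa|V|$, so $h(I)\neq0$. We claim that $I=(G,L)$. Since $\Phi(G,L)=0$, the claim yields $|h(G,L)|\ge e^{-\kappa|V|}$, and hence the theorem.

Suppose that $s_I(v)\le\epsilon\Delta/2$ for some $v$. Passing to $I^{v=a}$ adds $\kappa$ to $\Phi$ for the deleted node, and at most $\kappa$ for the colors removed at its neighbors. It also removes the term of $v$, which is at least $3\kappa$. Thus $|h(I^{v=a})|\le e^{-\kappa}|h(I)|$ for every $a$. By (\ref{e:mean}), $|h(I)|\le(1+4\rho/\epsilon)e^{-\kappa}|h(I)|$, contrary to (\ref{e:choice}). So all slacks of $I$ exceed $\epsilon\Delta/2$.

Now suppose that $I\ne(G,L)$. There are two cases.
\begin{itemize}
\item Some list of $I$ lacks a color of the original list. Let $J$ be $I$ with that color restored. Then $\Phi(J)\le\Phi(I)-\kappa/\Delta$, so $|h(I)-h(J)|\ge\kappa|h(I)|/(2\Delta)$. By (\ref{e:ban}), the left side is at most $8g(J)/(\epsilon\Delta)$.
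\item All lists of $I$ are intact. Let $J$ be $I$ with one missing node restored. Then $\Phi(J)=\Phi(I)-\kappa$, so $g(J)\ge|h(I)-h(J)|\ge\kappa|h(I)|/2$.
\end{itemize}
In both cases $g(J)\ge\epsilon\kappa|h(I)|/16$, and the slacks of $J$ are at least $\epsilon\Delta/2$. But $\Phi\le\Phi(I)+1$ on $B_{K'}(J)$, so $|h|\le e|h(I)|$ there. This contradicts (\ref{e:grad}) and (\ref{e:choice}).
\end{proof}

It remains to prove Proposition~\ref{p:decay}. If it fails, then for every $K$ there is a counterexample with $\rho,\theta\le1/K$ and $\Delta\ge K^2$. We show that $g(J)=o(\Gamma)$ along this sequence, which is a contradiction. Below, $o(\cdot)$ refers to the limit $K\to\infty$, and it is uniform over all instances, nodes, colors and test functions involved. An instance is \emph{near} $J$ if it is reached from $J$ by a number of moves that stays bounded as $K\to\infty$. Such instances are admissible.

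For $I$ near $J$, Lemma~\ref{l:bounds}, (\ref{e:ban}) and (\ref{e:mean}) give
\begin{equation}\label{e:lip}
|h(I-v)-h(I)|\le\Gamma,\qquad|h(I+(c,T))-h(I)|\le\frac{C\Gamma|T|}\Delta,\qquad\sum_ap_I(v,a)e_I(v,a)=o(\Gamma).
\end{equation}
The constant $C$ does not depend on the number of moves.

\subsection{The real measure}

Fix an ordering of $V$. A \emph{probe} is a pair $P=(c,T)$ with $|T|\le\Delta$. Its \emph{outcome} $X_P$ is the first node of $T$ with color $c$, or $\emptyset$ if there is none. A \emph{test} is a function of the outcome with values in $[-1,1]$. The next lemma concerns only $\mu_I$. Its proof is a local uniformity argument of the kind used in \cite{Hayes,EHSVY}.

\begin{lemma}\label{l:real}
In every admissible instance the following hold.
\begin{itemize}
\item[(a)] Let $u,u'\in V$, $P=(c,N(u))$, $P'=(c',N(u'))$ and $\omega=1\{c=c'\}|N(u)\cap N(u')|/\Delta$. For all tests $f,f'$,
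\[
|\Cov(f(X_P),f'(X_{P'}))|\le C\omega+o(1).
\]
\item[(b)] Let $\bar S_v(c)=\sum_{u\in N(v)}p_I(u,c)$. For $u\in U$ and $c\in L_I(u)$,
\[
p_I(u,c)=\frac{\E A_u(c)}{\E R_u}+o(1/\ell_u)=Q_u[\bar S](c)+o(1/\ell_u).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $S_v(c)=\sum_{x\in N(v)}\pi_x(c)$. These random variables lie in $[0,C]$, and $\E S=\bar S$. Write $\hat R_u=R_u[S]$. To the probe $P$ and the test $f$ associate
\[
F=f(\emptyset)e^{-S_u(c)}+\sum_{x\in N(u)}f(x)\pi_x(c)\exp\Big(-\sum_{x'\in N(u),\,x'<x}\pi_{x'}(c)\Big),
\]
and define $F'$ similarly.

\emph{Step 1.} By (\ref{e:cycles}), each node starts at most $2\theta\Delta^3+2\Delta^2=o(\Delta^3)$ closed walks of length four. This count is the squared norm of a row of the squared adjacency matrix. By Cauchy--Schwarz, any two nodes are therefore joined by $o(\Delta^2)$ walks of length three. So $W=N(u)\cup N(u')$ spans $o(\Delta^2)$ edges.

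Let $\cF$ be generated by the configuration outside $W$. For $x\in W$, define $\pi^\circ_x$ like $\pi_x$, but ignoring the $d_x$ neighbors of $x$ in $W$. These neighbors change $R_x$ by at most $d_x$, and they use a given color with probability at most $Cd_x/\Delta$. Hence, for every color $b$,
\begin{equation}\label{e:local}
\sum_{x\in W}\E|\pi_x(b)-\pi_x^\circ(b)|\le\sum_{x\in W}\frac{Cd_x}{\Delta^2}=o(1).
\end{equation}
In particular $F$ and $F'$ are within $o(1)$ in $L^1$ of $\cF$-measurable variables. So are $\ell_u/\hat R_u$ and $\ell_{u'}/\hat R_{u'}$ when $u,u'\in U$.

Given $\cF$, reveal for each $x\in W$ in turn whether $\sigma_x$ is $c$, $c'$ or neither. The conditional probability of $\sigma_x=b$ is a conditional expectation of $\pi_x(b)$. By (\ref{e:local}), these observations can be coupled, with failure probability $o(1)$, to independent ones with probabilities $\pi^\circ_x(b)\le C/\Delta$. In the independent model the two outcomes are within total variation distance $C\omega+C/\Delta$ of being independent. There the mean of $f(X_P)$ is, up to $O(1/\Delta)$, the value of $F$ computed from $\pi^\circ$. We conclude that
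\begin{equation}\label{e:pair}
\E f(X_P)=\E F+o(1),\qquad\big|\E\big[Y(f(X_P)-F)(f'(X_{P'})-F')\big]\big|\le C\omega+o(1),
\end{equation}
both for $Y=1$ and for $Y=\ell_u\ell_{u'}/(\hat R_u\hat R_{u'})$.

\emph{Step 2.} For the test $f=1\{X_P=\emptyset\}$ we have $f(X_P)=A_u(c)$ and $F=e^{-S_u(c)}$. Take $u=u'$ and $Y=1$ in (\ref{e:pair}), and sum over $c,c'\in L_I(u)$. This gives $\|R_u-\hat R_u\|=o(\ell_u)$.

Next take $c=c'$ and the second choice of $Y$, and sum over $u,u'\in N(v)$. The sum of $|N(u)\cap N(u')|$ over these pairs counts closed walks of length four at $v$, so it is $o(\Delta^3)$. Thus for every $v\in V$ and all fixed numbers $|a_u|\le1$,
\begin{equation}\label{e:weighted}
\Big\|\sum_{u\in N(v)}a_u\big(\pi_u(c)-Q_u[S](c)\big)\Big\|=o(1).
\end{equation}

\emph{Step 3.} By (\ref{e:weighted}) with $a_u=1$, all entries of $S-\cT S$ have norm $o(1)$. Apply Lemma~\ref{l:mf} to two independent copies of $S$. It gives $\|S_v(c)-\bar S_v(c)\|=o(1)$ for $v\in U$. So $R_u$ is within $o(\ell_u)$ of $R_u[\bar S]$ in $L^2$, and $\E A_u(c)=e^{-\bar S_u(c)}+o(1)$ by (\ref{e:pair}). Since $p_I(u,c)=\E[A_u(c)/R_u]$, this proves (b).

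By (\ref{e:weighted}), every sum $\sum_{u\in N(v)}a_u\pi_u(c)$ now has variance $o(1)$. Apply this first to the exponents in $F$, and then to the sum that remains when the exponents are replaced by their means. We find that $\Var F=o(1)$, and (a) follows from (\ref{e:pair}).
\end{proof}

\subsection{Second differences}

Call a random probe $P=(c,T)$ \emph{diffuse} if it has two properties.
\begin{itemize}
\item[(D1)] For an independent copy $(c',T')$, we have $\E[1\{c=c'\}|T\cap T'|]=o(\Delta)$.
\item[(D2)] In every admissible instance, and for every assignment of tests $f_P$ to probes, the function $\sigma\mapsto\E_Pf_P(X_P(\sigma))$ has variance $o(1)$.
\end{itemize}
We use two random probes. The \emph{color probe} at $u$ is $(c,N(u))$, with $c$ uniform in the list of $u$. The \emph{neighbor probe} at $(v,c)$ equals $(c,N(u))$ with probability $1/\Delta$ for each $u\in N(v)$, and $(c,\emptyset)$ otherwise. Both satisfy (D1), the second by the count of closed walks above. Both then satisfy (D2) by Lemma~\ref{l:real}(a). A probe can also be read as a ban, and we write $I+P$ accordingly.

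\begin{lemma}\label{l:probe}
Let $P$ be diffuse, let $I$ be near $J$, and let $M$ be a move.
\begin{itemize}
\item[(a)] The total variation distance between the laws of $X_P$ under $\mu_I$ and under $\mu_{I+M}$ has mean $o(1)$ over $P$.
\item[(b)] $\E_P\big|h(I+M+P)-h(I+M)-h(I+P)+h(I)\big|=o(\Gamma)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $f_P$ be a test attaining the distance. By (D2), $\E_Pf_P(X_P)$ is concentrated under $\mu_I$. By Lemma~\ref{l:bounds} the move changes the measure by a bounded density, so the mean changes by $o(1)$. If $M$ deletes a node, the outcome itself changes only when that node has the probed color, which has probability at most $C/\Delta$.

(b) Fix $m$. Let $P_i=(c_i,T_i)$, $1\le i\le m$, be independent copies of $P$, with outcomes $X=(X_1,\ldots,X_m)$. Put $I_0=I$ and $I_1=I+M$, and let $\nu_k$ be the law of $X$ in $I_k$. If $x$ is a possible value of $X$ in $I_k$, the event $X=x$ is described by an instance $I_k^x$. To obtain it, ban $c_i$ on the nodes of $T_i$ preceding $x_i$ (on all of $T_i$ if $x_i=\emptyset$), and assign $c_i$ to $x_i$. This takes at most $3m$ moves. The weights of the configurations with $X=x$ sum to $Z_y(I_k^x)$.

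Let $\nu$ be the product of the marginals of $\nu_0$, and let $\tau$ be the larger of the total variation distances from $\nu$ to $\nu_0$ and to $\nu_1$. We claim that $\E\tau=o(1)$. Given the first $i-1$ outcomes, the remaining nodes follow the measure of an instance at most $3m+1$ moves from $I$. This instance is independent of $P_i$. By repeated use of (a), the law of the outcome of $P_i$ in it is on average within $o(1)$ of its law in $I$. That outcome equals $X_i$ unless $c_j=c_i$ and $X_j\in T_i$ for some $j<i$, an event of probability $o(1)$ by (D1). The claim follows by coupling the outcomes one at a time.

Let $a_i(x)=1\{x_i=\emptyset\}$. Let $H_k(x)=h(I_k^x)-h(I_k)$ for possible $x$, and $H_k(x)=0$ otherwise. Then $|H_k|\le Cm\Gamma$ by (\ref{e:lip}). Splitting the partition functions according to $X$ gives the exact identity
\[
\nu_k(a_i=1)\,\big(h(I_k+P_i)-h(I_k)\big)=\Cov_{\nu_k}(a_i,H_k).
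\]
Replacing $\nu_k$ by $\nu$ on both sides costs at most $Cm\tau\Gamma$.

If $x$ is possible in both instances, then $I_1^x=I_0^x+M$. So (\ref{e:lip}) gives $|H_1(x)-H_0(x)|\le C\Gamma$, \emph{with no factor of $m$}. Let $\varphi=H_1-H_0$ at such $x$, and let $\varphi=0$ at the others, whose $\nu$-measure is at most $2\tau$. Since $\nu(a_i=1)\ge1/C$, we obtain
\[
\big|h(I_1+P_i)-h(I_1)-h(I_0+P_i)+h(I_0)\big|\le C|\Cov_\nu(a_i,\varphi)|+Cm\tau\Gamma .
\]
The $a_i$ are independent under $\nu$, so Bessel's inequality gives $\sum_i|\Cov_\nu(a_i,\varphi)|^2\le C\Gamma^2$. Averaging over $i$ and over the probes bounds the quantity in (b) by $C\Gamma/\sqrt m+o(\Gamma)$. This holds for every fixed $m$, and (b) follows.
\end{proof}

\begin{lemma}\label{l:delete}
Let $I$ be near $J$, let $u$ be a node of $I$, and let $M$ be any move other than the deletion of $u$. Then $e_{I+M}(u,\circ)=e_I(u,\circ)+o(\Gamma)$.
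\end{lemma}

\begin{proof}
Let $P_c=(c,N(u))$ and $b_c=\mu_{I-u}(X_{P_c}=\emptyset)$. By the last relation in (\ref{e:lip}),
\[
-e_I(u,\circ)=\sum_{c\in L_I(u)}\frac{b_c}{y_0\Delta+\sum_{c'\in L_I(u)}b_{c'}}\big(h(I-u+P_c)-h(I-u)\big)+o(\Gamma).
\]
The denominator is at least $\ell_u/C$, and each difference is at most $C\Gamma$. The same formula holds for $I+M$, where at most one color is missing from the list of $u$. Apply Lemma~\ref{l:probe} in $I-u$ to the color probe at $u$. On average over $c$, the move changes $b_c$ by $o(1)$ and the difference by $o(\Gamma)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:decay}}

Fix a node $v$ of $J$ and a color $c\in L_J(v)$. Let $I$ be near $J$ and let $M$ be a move. We first show that
\begin{equation}\label{e:history}
\sum_u\big|p_{I+M}(u,c)e_{I+M}(u,c)-p_I(u,c)e_I(u,c)\big|=o(\Gamma),
\end{equation}
where the sum is over the $u\in N(v)$ which belong to $I+M$ and have $c$ in their list there.

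With $P_u=(c,N(u))$ we have $e_I(u,c)=h(I+P_u)-h(I)+e_{I+P_u}(u,\circ)$. So Lemma~\ref{l:probe}(b) for the neighbor probe, together with Lemma~\ref{l:delete}, gives
\[
\frac1\Delta\sum_u|e_{I+M}(u,c)-e_I(u,c)|=o(\Gamma).
\]
By Lemma~\ref{l:probe}(a), the move changes $\E R_u$ by $o(\ell_u)$, and the total change of the numbers $\E A_u(c)$ is $o(\Delta)$. Hence Lemma~\ref{l:real}(b) gives $\sum_u|p_{I+M}(u,c)-p_I(u,c)|=o(1)$. Since $p\le C/\Delta$ and $|e|\le\Gamma$, we obtain (\ref{e:history}).

Let $u_1,\ldots,u_d$ be the neighbors of $v$ having $c$ in their list. Let $J_i$ be $J-v$ with $c$ banned at $u_1,\ldots,u_{i-1}$, so that $J_{d+1}=J^{v=c}$. By (\ref{e:ban}),
\[
e_J(v,c)-e_J(v,\circ)=-\sum_ip_{J_i}(u_i,c)\,e_{J_i}(u_i,c)+o(\Gamma).
\]
Fix $m$ and cut the indices into $m$ consecutive blocks of size at most $\lceil\Delta/m\rceil$. Replace each $J_i$ by the first instance of its block. By (\ref{e:lip}) this changes $e$ by at most $C\Gamma/m$. It changes $p=\E\pi_{u_i}(c)$ by at most $C/(m\Delta)$, by Lemma~\ref{l:bounds}. Each of the $m$ remaining instances is two moves from $J$, so (\ref{e:history}) allows us to replace it by $J$. Since $m$ is arbitrary,
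\begin{equation}\label{e:linear}
e_J(v,c)=e_J(v,\circ)-\sum_{u\in N(v)}p_J(u,c)\,e_J(u,c)+o(\Gamma).
\end{equation}
All terms now refer to the single instance $J$. Terms with $c\notin L_J(u)$ are read as zero.

For every node $v$ and color $c$, let $w_v(c)=\Gamma^{-1}\sum_{u\in N(v)}p_J(u,c)\,\mathrm{Re}\,e_J(u,c)$. These numbers are bounded by $C$. Let $\bar S$ be as in Lemma~\ref{l:real}, for the instance $J$. From (\ref{e:linear}), the last relation in (\ref{e:lip}) and Lemma~\ref{l:real}(b),
\[
\Gamma^{-1}\mathrm{Re}\,e_J(v,c)=-w_v(c)+\sum_bQ_v[\bar S](b)\,w_v(b)+o(1).
\]
Apart from the error term, the right side is the derivative of $\log Q_v[\bar S+tw](c)$ at $t=0$. Therefore, for each fixed $t\in(0,1)$, we have entrywise
\[
\cT\bar S=\bar S+o(1),\qquad\cT(\bar S+tw)=\bar S+tw+O(t^2)+o(1).
\]
Lemma~\ref{l:mf} gives $t|w_v(c)|\le Ct^2+o(1)$, and so $w_v(c)=o(1)$. The imaginary parts are treated in the same way. Now (\ref{e:linear}) says that $e_J(v,c)=e_J(v,\circ)+o(\Gamma)$ for all $c\in L_J(v)$. By (\ref{e:lip}) the mean of $e_J(v,\cdot)$ is $o(\Gamma)$, so $g(J)=o(\Gamma)$. This proves Proposition~\ref{p:decay}. \qed

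\section{Extension: dense graphs}\label{s:dense}

\subsection{The result}

When the slack is proportional to the number of nodes, no assumption on the graph is needed.

\begin{theorem}\label{t:dense}
For every $\epsilon\in(0,1)$, $Z(G,L)$ has a deterministic FPTAS on all pairs with $|L(v)|\ge|N(v)|+\epsilon|V|$ for every $v$.
\end{theorem}

\begin{coro}
For every $\alpha>1$ and $\gamma>0$, there is a deterministic FPTAS for the number of $q$-colorings of graphs of maximum degree $\Delta\ge\gamma|V|$ with $q\ge\alpha\Delta$. For every $\alpha<1$ there is none, unless P$=$NP.
\end{coro}

\begin{proof}
The first claim is immediate from the theorem. For the second, join a graph $H$ completely to a clique on $m=\lceil|V(H)|/(1-\alpha)\rceil$ nodes, and take $q=m+3$. Then $\Delta=|V|-1$ and $q\ge\alpha\Delta$, and a $q$-coloring exists exactly when $H$ is $3$-colorable.
\end{proof}

To prove Theorem~\ref{t:dense}, take $\Delta=|V|$. If $|V|<\Delta_0$, we count exactly by inclusion--exclusion over the edges. Otherwise we use the same algorithm. Condition (\ref{e:cycles}) entered Section~\ref{s:cd} only through the proof of Proposition~\ref{p:decay}, so it suffices to prove that proposition with $\Delta=|V|$ in place of (\ref{e:cycles}). We keep the asymptotic conventions of Section~\ref{s:cd}.

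Write $\Lambda_c=\sigma^{-1}(c)$. By Lemma~\ref{l:bounds}, in every admissible instance
\begin{equation}\label{e:tail}
\mu_I(\Lambda_c=\emptyset)\ge1/C,\qquad\mu_I(|\Lambda_c|\ge j)\le C^j/j!.
\end{equation}
We will also use an elementary bound. For a random set $\Lambda$ and complex numbers $k_u$, put $k(\Lambda)=\sum_{u\in\Lambda}k_u$. Comparing two independent copies of $\Lambda$ shows that
\begin{equation}\label{e:var}
\Var\,k(\Lambda)\ge\Pr(\Lambda=\emptyset)\sum_u\Pr(\Lambda=\{u\})|k_u|^2 .
\end{equation}

\subsection{The real measure}

The recoloring in the next proof is the ghost construction of Yang \cite{Yang}, applied to two colors at once.

\begin{lemma}\label{l:densereal}
In an admissible instance, let $c\ne c'$, and let $f,f'$ be functions with values in $[-1,1]$. Then $\Cov(f(\Lambda_c),f'(\Lambda_{c'}))=o(1)$.
\end{lemma}

\begin{proof}
For $z$ in the box $\prod_u[1/\ell_u,C/\ell_u]$, let $\nu_{c,z}$ be the hard-core measure with activities $z$ on the nodes whose list contains $c$. It gives an independent set $\Lambda$ probability $\prod_{u\in\Lambda}z_u/\Xi_c(z)$. Since $\sum_uz_u\le C$, it satisfies the bounds (\ref{e:tail}), and $\nu_{c,z}$ is $C$-Lipschitz in total variation with respect to the $\ell_1$ norm of $z$. Let $z_u(\sigma)=1/R_u(\sigma)$.

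Resample the nodes of $\Lambda_c\cup\Lambda_{c'}$ one at a time from their conditional distributions, with $c$ and $c'$ excluded. Call the result $\sigma^*$. Let $\Lambda,\Lambda'$ be disjoint independent sets on which $c$ and $c'$, respectively, are allowed, and let $j=|\Lambda|+|\Lambda'|$. The joint probability of $\sigma^*$, $\Lambda_c=\Lambda$ and $\Lambda_{c'}=\Lambda'$ equals
\[
\mu_I(\sigma^*)\prod_{u\in\Lambda\cup\Lambda'}\frac1{R_u(\sigma^*)+O(j)}.
\]
Large values of $j$ are unlikely by (\ref{e:tail}), and independent samples from the two hard-core measures intersect with probability $O(1/\Delta)$. So the conditional law of $(\Lambda_c,\Lambda_{c'})$ given $\sigma^*$ is, on average, within $o(1)$ of $\nu_{c,z(\sigma^*)}\otimes\nu_{c',z(\sigma^*)}$. Also $\sum_u|z_u(\sigma)-z_u(\sigma^*)|=O(j/\Delta)$. Hence, with $z=z(\sigma)$,
\begin{equation}\label{e:densepair}
\E f(\Lambda_c)=\E\,\nu_{c,z}(f)+o(1),\qquad\E\big[(f(\Lambda_c)-\nu_{c,z}(f))(f'(\Lambda_{c'})-\nu_{c',z}(f'))\big]=o(1).
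\end{equation}
It remains to show that $\nu_{c,z}(f)$ is concentrated.

Consider $\Psi=y_0\Delta\sum_uz_u+\sum_c\log\Xi_c(z)$ as a function of the variables $t_u=\log z_u$. Its partial derivatives are
\[
\partial_u\Psi=y_0\Delta z_u+\frac{z_u}{1+z_u}\sum_{c\in L_I(u)}\nu_{c,z}(\Lambda\cap N(u)=\emptyset).
\]
Apply (\ref{e:densepair}) to the functions $A_u(c)$ and sum over pairs of colors. At $z=z(\sigma)$ this gives $\partial_u\Psi=z_uR_u+o(1)=1+o(1)$ in $L^2$.

By (\ref{e:var}), the Hessian of $\Psi$ satisfies, throughout the box,
\[
k^{T}\nabla^2\Psi\,k\ge\sum_c\Var_{\nu_{c,z}}k(\Lambda)\ge\frac1C\sum_u|L_I(u)|z_uk_u^2\ge\frac1C\sum_uk_u^2 .
\]
So for the vectors $t,t'$ of two independent configurations,
\[
\E|t-t'|^2\le C\,\E|\nabla\Psi(t)-\nabla\Psi(t')|^2=o(\Delta).
\]
Therefore $\E\sum_u|z_u-z_u'|=o(1)$, and $\nu_{c,z}(f)$ has variance $o(1)$.
\end{proof}

In particular the color probes are diffuse. Lemma~\ref{l:probe} applies to them, and Lemma~\ref{l:delete} holds with the same proof.

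\subsection{Correlation decay analysis}

\begin{proof}[Proof of Theorem~\ref{t:dense}]
We must show that $g(J)=o(\Gamma)$. Let $k_u=e_J(u,\circ)$. Let $J_{c,\Lambda}$ be obtained from $J$ by banning $c$ everywhere, which is now a single move, and deleting $\Lambda$. For sets $\Lambda$ of bounded size, repeated use of Lemma~\ref{l:delete} gives
\[
h(J_{c,\Lambda})=h(J_{c,\emptyset})+k(\Lambda)+o(\Gamma).
\]

Fix $j$. Scan the nodes of $J$ in order, and stop once $j$ nodes of color $c$ have been found. Each result of the scan is described by an instance $O(j)$ moves from $J$, and $h(J)$ is the $\mu_J$-average of $h$ over these instances. If fewer than $j$ nodes are found, the instance is $J_{c,\Lambda_c}$. By (\ref{e:tail}) and (\ref{e:lip}), the other results contribute an error $O(jC^j/j!)\Gamma$. The same argument applies to $J^{u=c}$. Since $j$ is arbitrary,
\begin{equation}\label{e:denselinear}
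e_J(u,c)=\E[k(\Lambda_c)\mid u\in\Lambda_c]-\E k(\Lambda_c)+o(\Gamma).
\end{equation}

Insert this into $\sum_ap_J(u,a)e_J(u,a)=o(\Gamma)$, multiply by $\overline{k_u}$, and sum over $u$. The result is
\[
\sum_c\Var\,k(\Lambda_c)+\sum_up_J(u,\circ)|k_u|^2=o(\Delta\Gamma^2).
\]
For $c\in L_J(u)$ we have $\mu_J(\Lambda_c=\{u\})\ge\mu_J(\Lambda_c=\emptyset)/\ell_u$. So (\ref{e:var}) and (\ref{e:tail}) give $\sum_u|k_u|^2=o(\Delta\Gamma^2)$, and hence $\sum_u|k_u|=o(\Delta\Gamma)$.

Every marginal probability of a color is at most $C/\Delta$, both in $J$ and in $J^{u=c}$. Thus (\ref{e:denselinear}) reduces to $e_J(u,c)=k_u+o(\Gamma)$. A last use of (\ref{e:lip}) gives $k_u=o(\Gamma)$ for every $u$, and so $g(J)=o(\Gamma)$.
\end{proof}

\section{Comparison with arguments based on spatial decay}\label{s:comp}

For constant $\Delta$, a suitable decay of correlations under the real measure already leads to an FPTAS \cite{CFGZZ} and to a zero-free region \cite{ShaoShi}. The natural way to use such decay is to fix the colors on a sphere around a node. This involves a number of nodes that grows with $\Delta$, and the resulting exponents and widths grow or shrink with it. In Proposition~\ref{p:decay} only boundedly many nodes are ever fixed. All other information is obtained by asking whether one color appears in a set, and such a question has bounded effect for every $\Delta$.

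The recursion of \cite{GK} also uses only operations of this kind. Its analysis, however, must allow the errors in different branches of the computation tree to be unrelated. Lemma~\ref{l:probe} shows that they are related, because they are all increments of one function $h$. This is what permits the passage to the single-instance equation (\ref{e:linear}), which is stable for every $\alpha>1$.

\section{Conclusions}\label{s:concl}

We have shown that list colorings with $(1+\epsilon)\Delta$ colors can be counted approximately in deterministic polynomial time, with no bound on the degree, on graphs with few four-cycles and on dense graphs. The maximum principle and Lemma~\ref{l:probe} do not depend on the structure of the graph. The structure is used to decorrelate the colors and to solve the final linear equation. We solved it by contraction in the first case and by convexity in the second.

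The main open case lies between the two: sparse graphs with many four-cycles, and in particular general triangle-free graphs. It would also be interesting to reduce the slack to a constant, as conjectured in \cite{GK}, and to obtain explicit values for $\theta$, $\Delta_0$ and the exponent, which we have not tracked.

\end{document}
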